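# Gorenstein rings of codimension five: transcendental Poincaré series and universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gorenstein local rings of codimension at most four have rational Poincaré series, and their Tor algebras are classified. We show that both results fail in codimension five. There is an Artinian Gorenstein algebra in five variables, and a Gorenstein unique factorization domain of codimension five, whose Poincaré series is transcendental. More generally, the Hilbert series of every noncommutative quadratic algebra is encoded in the Poincaré series of such a ring. An essentially arbitrary symmetric bilinear map occurs in its Tor algebra. The same universality holds for Cohen–Macaulay normal domains of codimension four.

## 1. Introduction

Let $R$ be a noetherian local ring, or a standard graded algebra, with residue field $k$. Its Poincaré series is
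$$P_R(t)=\sum_i \dim_k \operatorname{Tor}_i^R(k,k)\,t^i .$$
Let $K^R$ be the Koszul complex on a minimal generating set of the maximal ideal. The *Tor algebra* of $R$ is $A(R)=H(K^R)$. It equals $\operatorname{Tor}^Q(R,k)$ when $R=Q/I$ is a minimal presentation with $Q$ regular. By *codimension* we mean $\operatorname{edim}R-\operatorname{depth}R$.

Kustin [K] ends his paper on a family of Gorenstein domains by asking whether they are factorial, what their Tor algebras are, and whether their Poincaré series are rational. The last two questions belong to a general program: classify the Tor algebras of a class of rings, and deduce rationality. We determine the codimension in which this program stops for Gorenstein rings, and show that factoriality does not help.

### Previous results

* In codimension at most 3, Tor algebras are classified and Poincaré series are rational (Weyman [W]; Avramov, Kustin and Miller [AKM]).
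* The same holds for Gorenstein rings of codimension at most 4 (Kustin and Miller [KM]; Jacobsson, Kustin and Miller [JKM]; [AKM, Theorem 6.4]). Over an algebraically closed field, both classifications give finitely many algebras for each list of Betti numbers.
* Rationality is also known for special families in high codimension. Examples are generic Artinian Gorenstein algebras [RS] and generic determinantal rings in characteristic zero [SVW].
* Anick [An] found an irrational Poincaré series in embedding dimension 5. Roos [R] found a transcendental one in embedding dimension 4.
* Bøgvad [B] found Gorenstein rings with transcendental Poincaré series, in embedding dimension 12. I know of no earlier Gorenstein example of codimension 5.

### New results

Throughout, $k$ is an infinite field of any characteristic. Consider the following four classes of $k$-algebras with residue field $k$:

1. standard graded Artinian algebras of embedding dimension 4;
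2. Cohen–Macaulay normal local domains of codimension 4, essentially of finite type;
3. standard graded Artinian Gorenstein algebras of embedding dimension 5;
4. Gorenstein local unique factorization domains of codimension 5, essentially of finite type.

**Theorem A.** *Each of the four classes contains a ring whose Poincaré series is transcendental over $\mathbb C(t)$, and whose Poincaré series has a transcendental number as its radius of convergence.*

Tensoring with copies of $k[x]/(x^2)$ gives examples in every higher codimension. Hence **all Gorenstein local rings of codimension $c$ have rational Poincaré series if and only if $c\le 4$.**

**Theorem B.** *Let $N$ be any associative graded $k$-algebra with $g\ge1$ generators of degree one and quadratic relations. Let $H_N$ be its Hilbert series. Each of the four classes contains a ring $R$ such that*
$$\frac{t(1+t)^{\operatorname{edim}R}}{P_R(t)}=p(t)-(1+t)(1-t^2)^{n+1}(1-gt^3)^2\,H_N(t^3) \tag{1}$$
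*for some $n\ge 3$ and some $p\in\mathbb Z[t]$.*

By [AG] and [L], the Poincaré series of any noetherian local $k$-algebra with residue field $k$ is rationally related to some such $H_N$. So, up to rational relations and the substitution $t\mapsto t^3$, all these series already occur in each of the four classes.

**Theorem C.** *Let $\mu:V_0\times V_0\to C$ be a symmetric bilinear map of finite-dimensional $k$-spaces, alternating if $\operatorname{char}k=2$. Each of the four classes contains a ring whose Tor algebra $T$ has the following property. The product*
$$T_2\times T_2\to T_4/T_1T_3$$
*is obtained from $\mu$ by composing with a surjection $T_2\to V_0$ and an injection $C\to T_4/T_1T_3$. The numbers $\dim T_i$ depend only on the class and on $\dim V_0$ and $\dim C$.*

If $\mu$ has zero radical and its values span $C$, then $T$ determines $\mu$ up to isomorphism. For $\dim V_0=\dim C=6$, such maps depend on at least 90 parameters, while $GL_6\times GL_6$ has dimension 72. Thus each class contains infinitely many nonisomorphic Tor algebras with the same Betti numbers.

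The existence of a transcendental series in embedding dimension four is due to Roos. To my knowledge, the Gorenstein statements, the statements about normal domains, and Theorems B and C are new. I do not decide the questions in [K] for the particular rings studied there.

### Method

We intersect two Hilbert–Burch schemes in $\mathbb P^6$. Removing planes from the intersection imposes prescribed relations on its Tor algebra. Adding complete intersections then selects a diagonal subalgebra. Gaps in the internal degrees force the Koszul complex to be formal. Finally, we factor out a canonical ideal.

The two modifications are analogues of factoring out socle elements [LA] and of trimming [CVW]. The use of a trivial extension by the dual follows [B]. Other borrowed ideas are credited where they occur.

## 2. Conventions

We write $(-)^*$ for the $k$-dual and $\Sigma$ for the shift in homological degree. For augmented DG $k$-algebras, $K\simeq K'$ means that they are joined by a chain of quasi-isomorphisms.

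For a DG $K$-module $M$, put $P^K_M=\sum_i\dim\operatorname{Tor}_i^K(M,k)t^i$, and put $P_K=P^K_k$. When the differentials are zero, these series count the usual bigraded Tor by total degree. We use three standard facts.

* **(F1)** $P_R=(1+t)^{\operatorname{edim}R}P_{K^R}$. Moreover, $K\simeq K'$ implies $P_K=P_{K'}$ [Av, 1.6–1.7].
* **(F2)** If a regular sequence $\mathbf z$ is part of a minimal generating set of the maximal ideal, then $K^R\simeq K^{R/(\mathbf z)}$.
* **(F3)** Let $A$ be a connected graded-commutative algebra and $M$ a positively graded $A$-module, both finite-dimensional. Then the trivial extension satisfies $P_{A\ltimes M}=P_A/(1-tP^A_M)$. See [G], and [Av, Appendix] for the graded version.

## 3. A surface in $\mathbb P^6$

Fix $\mu$ as in Theorem C. Extending $\mu$ by zero if necessary, assume $\dim V_0\ge2$. Put
$$V=V_0\oplus k\varepsilon\oplus C,\qquad n=\dim V\ge3,\qquad W=k^{n+1}.$$
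Extend $\mu$ to $V$ through the projection $V\to V_0$.

**Lemma 1.** *There is a surjection $\beta:V\otimes V\to C$ such that $\beta(v,v')+\beta(v',v)=\mu(v,v')$, and whose kernel $\Theta$ has a basis of pure tensors $v_i\otimes v_i'$, $1\le i\le m$.*

*Proof.* The hypothesis on $\mu$ gives a bilinear map $\beta_0$ on $V_0$ with $\mu(e,e')=\beta_0(e,e')+\beta_0(e',e)$. Define
$$\beta(e+a\varepsilon+c,\ e'+a'\varepsilon+c')=\beta_0(e,e')+a'c-ac'.$$
Its symmetrization is $\mu$. Of the nine summands of $V\otimes V$, it kills all except possibly $V_0\otimes V_0$, $C\otimes\varepsilon$ and $\varepsilon\otimes C$. It also kills
$$(e+\varepsilon)\otimes(e'+\beta_0(e,e'))\quad\text{and}\quad(\varepsilon+c)\otimes(\varepsilon+c).$$
So, modulo the pure tensors in $\Theta$, the space $V\otimes V$ is spanned by $\varepsilon\otimes C$. This subspace maps isomorphically onto $C$. ∎

### Two matrices

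Let $S=k[x_0,\dots,x_6]$, with homogeneous maximal ideal $\mathfrak m$. Choose general planes $\Pi_1,\dots,\Pi_m$ and general three-dimensional linear subspaces $L_0,\dots,L_n$ of $\mathbb P^6$. Each $\Pi_i$ is disjoint from all the other subspaces. Two of the $L_j$ meet in a point, and no three meet.

Identify $V$ with $k^n$. Fix a scalar $(n+1)\times n$ matrix $\Lambda$ of rank $n$ whose rows $\lambda_0,\dots,\lambda_n$ are pairwise independent.

Let $\mathcal F$ be the coherent sheaf of pairs $(B,B')$ of $(n+1)\times n$ matrices of functions such that:

* $Bv_i=B'v_i'=0$ on $\Pi_i$, for each $i$;
* $B=B'$ on $L_j$, and row $j$ of $B$ vanishes on $L_j$, for each $j$.

Choose $d\ge2$ large enough for two things to hold. First, $\mathcal F(d)$ is globally generated. Second, some form $q$ of degree $d$ vanishes on every $\Pi_i$ and at none of the points $L_j\cap L_{j'}$. Put
$$Y_j=L_j\cap V(q).$$
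These are pairwise disjoint complete intersection surfaces of type $(1,1,1,d)$.

For a general section $(B,B')$ of $\mathcal F(d)$, put
$$M=q\Lambda+B,\qquad M'=q\Lambda+B'.$$
Let $\Delta_j$ and $\Delta_j'$ be the signed maximal minors obtained by deleting row $j$. They have degree $D=nd$. Let $X$ be the scheme defined by
$$I_X=I_n(M)+I_n(M').$$

**Lemma 2.** *The following hold, where points are geometric points and $\mathfrak m_x$ is the maximal ideal at $x$.*

(a) *$\dim X\le2$ and $\dim(X\cap Y_j)\le1$. Both $M$ and $M'$ have rank $n-1$ at every point of $X$. In particular, $I_X$ is locally generated by four elements.*

(b) *At each $x\in\Pi_i$, three of these four generators are independent in $I_{\Pi_i}/\mathfrak m_xI_{\Pi_i}$.*

(c) *At each $x\in X\cap Y_j$, we have $I_X=(a_1,a_2,a_3,\Delta_j)$ locally, where $a_1,a_2,a_3\in I_{Y_j}$ are independent in $I_{Y_j}/\mathfrak m_xI_{Y_j}$.*

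*Proof.* Work over $\bar k$. Global sections map onto each fiber $\mathcal F\otimes k(x)$. Suppose a condition has codimension $c$ in each fiber over a locus of dimension $s$. By counting dimensions in the incidence variety, a general section satisfies it on a set of dimension at most $s-c$. This set is empty if $c>s$. Since $k$ is infinite, general sections exist over $k$.

(a) The $a\times b$ matrices of rank at most $r$ have codimension $(a-r)(b-r)$. This gives the following table. Its last column is the codimension of the condition that $x\in X$ and one of the matrices has rank at most $n-2$.

| Position of $x$ | Dimension | Possible values of $M(x),M'(x)$ | Codimension of $x\in X$ | Further rank drop |
|---|---|---|---|---|
| off all $\Pi_i,L_j$ | 6 | arbitrary | 4 | 8 |
| on $\bigcup L_j$, with $q\ne0$ | 3 | equal; one or two independent rows fixed, the others arbitrary | 2 | at least 6 |
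| on $Y_j$ | 2 | equal; row $j$ zero, the others arbitrary | 1 | 4 |
| on $\Pi_i$ | 2 | arbitrary maps on $V/kv_i$ and $V/kv_i'$ | 0 | 3 |

This proves the statements about dimension and rank. Where $M$ has rank $n-1$, the ideal $I_n(M)$ is generated by the two maximal minors containing a chosen invertible block of size $n-1$. The same applies to $M'$.

(b) Fix $M(x)$ and $M'(x)$, of rank $n-1$. Up to units, the four generators have classes $\psi Mv_i$ and $\psi'M'v_i'$ in the four-dimensional space $I_{\Pi_i}/\mathfrak m_xI_{\Pi_i}$. Here $\psi$ and $\psi'$ run through bases of the left kernels of $M(x)$ and $M'(x)$. These four classes vary freely in the fiber of $\mathcal F$. The condition that they span a space of dimension at most 2 has codimension $4>2$.

(c) Let $M_j$ be $M$ with row $j$ deleted. Fix $M_j(x)$ of rank $n-1$, with kernel spanned by $v$. Choose $s\neq j$ so that the rows other than $s$ and $j$ are independent at $x$. Then $I_X=(a_1,a_2,a_3,\Delta_j)$ near $x$, where
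$$a_1=\Delta_s,\qquad a_2=\Delta_s'-\Delta_s,\qquad a_3=\Delta_j'-\Delta_j .$$
These three elements lie in $I_{Y_j}$. Consider their classes in
$$I_{Y_j}/\mathfrak m_xI_{Y_j}=\bar k\,q\ \oplus\ I_{L_j}/\mathfrak m_xI_{L_j}.$$
Expanding the determinants shows that, up to nonzero scalars, the classes are
$$(Mv)_j,\qquad ((M'-M)v)_j,\qquad \operatorname{tr}\bigl(\operatorname{adj}(M_j(x))\,(M_j'-M_j)\bigr).$$
Their $q$-components are $\lambda_j(v),0,0$. Their components in the three-dimensional second summand vary freely and independently.

The choices of $M_j(x)$ with $\lambda_j(v)\ne0$ have codimension 1, and dependence of the three classes imposes 2 more conditions. The choices with $\lambda_j(v)=0$ have codimension 2, and dependence imposes 1 more condition. In both cases the total is $3>2$. ∎

Each of $I_n(M)$ and $I_n(M')$ has height at most 2, and their sum has height at least 4. So both have height 2. Their Hilbert–Burch resolutions have the form
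$$0\to V\otimes S(-D-d)\to W\otimes S(-D)\to S .$$
The tensor product of these two complexes has length 4 and is exact off $V(I_X)$. By the acyclicity lemma, it is the minimal resolution of $R_X=S/I_X$. Hence $R_X$ is Cohen–Macaulay of dimension 3. The last free module in its resolution is $V\otimes V\otimes S(-\sigma)$, where $\sigma=2D+2d$.

### Removing the planes

The functor $(-)^\dagger=\operatorname{Ext}^4_S(-,S)$ is an exact duality on graded Cohen–Macaulay modules of dimension 3. For such a module $\mathcal M$, there is a natural isomorphism
$$\operatorname{Tor}_4^S(\mathcal M,k)\cong(\mathcal M^\dagger\otimes k)^*.$$

The module $R_X^\dagger$ is a twist of $\operatorname{coker}M^{\mathsf T}\otimes_S\operatorname{coker}M'^{\mathsf T}$. It is generated by $(V\otimes V)^*$ in degree $-\sigma$. Since $Mv_i$ and $M'v_i'$ vanish on $\Pi_i$, evaluation at the tensors $v_i\otimes v_i'$ defines a homomorphism
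$$R_X^\dagger\to\bigoplus_i (S/I_{\Pi_i})(\sigma).$$
It is surjective by Nakayama's lemma, because these tensors are independent. Its kernel has depth 3. Dualizing gives an exact sequence
$$0\to\bigoplus_{i=1}^m(S/I_{\Pi_i})(4-\sigma)\to R_X\to R'\to0. \tag{2}$$
Here $R'=S/I'$ is Cohen–Macaulay of dimension 3. On $\operatorname{Tor}_4^S(-,k)$, the first map of (2) is the inclusion $\Theta\subset V\otimes V$.

Away from the planes, $I'$ and $I_X$ agree locally. At a point of $\Pi_i$, the ring of $X$ is Gorenstein. There the surjection above is isomorphic to $\mathcal O_X\to\mathcal O_{\Pi_i}$, so $I'=I_X:I_{\Pi_i}$ locally.

By Lemma 2(b), we can write $I_{\Pi_i}=(y_1,\dots,y_4)$ and $I_X=(y_1,y_2,y_3,by_4)$ at such a point. Then $I'=(y_1,y_2,y_3,b)$. Therefore $\operatorname{Proj}R'$ is a local complete intersection.

### Adding the surfaces $Y_j$

Define
$$I=I'\cap\bigcap_{j=0}^n I_{Y_j},\qquad R=S/I.$$
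Modulo $I_{Y_j}$, we have $\Delta_s=\Delta_s'$ for all $s$, and $\Delta_s=0$ for $s\ne j$. So the image of $I_X$ in $\bigoplus_jS/I_{Y_j}$ is
$$\mathcal N=\bigoplus_j\Delta_j\cdot(S/I_{Y_j}).$$

By Lemma 2(a), $\Delta_j$ is regular on $S/I_{Y_j}$. Thus $\mathcal N\cong\bigoplus_j(S/I_{Y_j})(-D)$, and each ideal $(I_{Y_j},\Delta_j)$ is saturated. Since $I'$ and $I_X$ agree near $Y_j$, it follows that $I'\subset(I_{Y_j},\Delta_j)$. So $I'$ also has image $\mathcal N$. We obtain
$$0\to\mathcal N\to R\to R'\to0. \tag{3}$$

Hence $R$ is Cohen–Macaulay of dimension 3. At a point of $X\cap Y_j$, Lemma 2(c) lets us write $I_{Y_j}=(a_1,a_2,a_3,b)$. Then $I=(a_1,a_2,a_3,b\Delta_j)$ there. At every other point, $I$ agrees with $I'$ or with one $I_{Y_j}$. Therefore **$R$ is a complete intersection at every prime other than $\mathfrak m$.**

## 4. The Koszul complex of $R$

Change coordinates so that $x_0,x_1,x_2$ is regular on $R$. Put $R_0=R/(x_0,x_1,x_2)$. Since $I\subset\mathfrak m^2$, this ring belongs to class 1.

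Let $E=W\oplus V$, with $W$ in homological degree 1 and $V$ in homological degree 2. Regard $\Theta\subset V\otimes V$ as a subspace of $E\otimes E$.

**Proposition 3.** *The algebra $A=A(R)$ has a graded decomposition $A=k\oplus E\oplus F$ with $E\cdot E\subset F$ and $A_+F=0$. There is an embedding $(E\otimes E)/\Theta\subset F$ under which*
$$ab=a\otimes b+(-1)^{|a||b|}\,b\otimes a\qquad(a,b\in E). \tag{4}$$
*Moreover, $K^R\simeq K^{R_0}\simeq A$. The numbers $\dim A_i$ depend only on $n$ and $m$.*

*Proof.* In this proof, "degree" means internal degree, and $\operatorname{Tor}_i(-)$ means $\operatorname{Tor}_i^S(-,k)$. Since $n\ge3$ and $d\ge2$, we have
$$D+d+3<2D\le\sigma-4,\qquad \sigma<3D. \tag{5}$$

*Step 1: the intersection.* Each Hilbert–Burch ring has Tor algebra $k\oplus E$, with $E^2=0$ for degree reasons. The Künneth formula gives an algebra isomorphism
$$A(R_X)=(k\oplus E)\otimes(k\oplus E).$$
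The subspace $E\otimes1\oplus1\otimes E$ lies in degrees $D$ and $D+d$. The subspace $E\otimes E$ lies in degrees $2D$, $2D+d$ and $\sigma$.

*Step 2: removing the planes.* For the left term of (2), $\operatorname{Tor}_i$ lies in degree $\sigma-4+i$. When $i\le3$, this exceeds every degree occurring in $A_i(R_X)$.

So the algebra map $A(R_X)\to A(R')$ has kernel exactly $\Theta$. Its cokernel lies in degrees between $\sigma-4$ and $\sigma$. In particular, the part of $A(R')_+$ in degrees below $2D$ is $E\otimes1\oplus1\otimes E$.

*Step 3: adding the surfaces.* The modules $\operatorname{Tor}_i(\mathcal N)$ lie in degrees between $D$ and $D+d+3$. By (3) and (5), the algebra map $\pi:A\to A(R')$ is bijective in degrees at least $2D$. Also $A_+=A'\oplus A''$, where $A'$ lies in degrees $[D,2D)$ and $A''$ lies in degrees $[2D,3D)$.

On $E\otimes1$, the connecting homomorphism of (3) is induced by $I_n(M)\to\mathcal N$. This map lifts to the identity on the free covers $W\otimes S(-D)$. So it is the identity $W\to\operatorname{Tor}_0(\mathcal N)=W$. It sends $v\in V$ to
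$$\bigl((Mv)_j\bigr)_j=\bigl(\lambda_j(v)\,q\bigr)_j\in\operatorname{Tor}_1(\mathcal N)=\bigoplus_j\bigl(I_{Y_j}/\mathfrak mI_{Y_j}\bigr)(-D).$$
The equality holds because $(I_{L_j})_d\subset\mathfrak mI_{Y_j}$ for $d\ge2$. The resulting map on $E$ is injective, since $\Lambda$ has rank $n$.

The same computation with $M'$ gives the same map on $1\otimes E$. Therefore
$$\pi(A')=\{\hat a: a\in E\},\qquad \hat a=a\otimes1-1\otimes a.$$

Choose a homogeneous lift of this subspace to $A'$ and identify it with $E$. Put $F=\ker\pi\oplus A''$. All products of elements of $A_+$ lie in $A''$, where $\pi$ is injective. Hence $A_+\ker\pi=0$. Also $A_+A''=0$ for degree reasons. Finally,
$$\hat a\hat b=-\bigl(a\otimes b+(-1)^{|a||b|}b\otimes a\bigr).$$
Absorbing the minus sign into the embedding gives (4). The two long exact sequences determine $\dim A_i$ from $n$ and $m$.

*Step 4: formality.* Let $K=K^{R_0}$, whose homology is $A$ with the same internal grading. Choose homogeneous cycles representing a basis of $A'$, and let $\widetilde A'$ be their span. Then
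$$K'=k\oplus\widetilde A'\oplus K_{\ge2D}$$
is a DG subalgebra of $K$, where the subscript refers to internal degree. The inclusion is a quasi-isomorphism.

Choose a homogeneous chain map $K'\to A$ sending each cycle to its class. It respects products of two elements of $\widetilde A'$, because these products are cycles. Every other product of elements of positive degree has degree at least $3D$, where $A$ vanishes. So $K'\to A$ is a quasi-isomorphism of DG algebras. ∎

## 5. The Gorenstein ring

The ring $R$ is generically Gorenstein. Its canonical module is therefore isomorphic, up to a twist, to a proper homogeneous ideal $J$. Put
$$G=R/x_0J.$$
Since $x_0J$ is also a canonical ideal, $G$ is Gorenstein of dimension 2 [BH, 3.3.18]. Its embedding dimension is 7, so its codimension is 5. An Artinian reduction $G_0$ belongs to class 3.

Away from $\mathfrak m$, the ideal $x_0J$ is invertible. So $G$ too is a complete intersection at every prime other than $\mathfrak m$.

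**Proposition 4.** $K^{G_0}\simeq K^G\simeq A\ltimes\Sigma^5A^*$.

*Proof.* Put $\bar J=J/x_0J$. The Koszul complex $K(x_0;G)=G\oplus Ge$ has $H_0=R/x_0R$ and $H_1=\bar Je$. The subspace $\bar Je$ is a DG ideal with square zero, and it is killed by $x_0$ and by $e$. So there are quasi-isomorphisms of DG $S$-algebras
$$K(x_0;G)\longleftarrow K(x_0;R)\ltimes\Sigma\bar J\longrightarrow(R/x_0R)\ltimes\Sigma\bar J .$$

Tensor them with the Koszul complex of $S$ on $x_1,\dots,x_6$. The sequence $x_1,x_2$ is regular on $R/x_0R$ and on $\bar J$, and $J/(x_0,x_1,x_2)J\cong R_0^*$. With $K=K^{R_0}$, we obtain
$$K^G\simeq K\ltimes\Sigma(K\otimes_{R_0}R_0^*)\cong K\ltimes\Sigma^5K^*.$$
The last isomorphism is the self-duality of a Koszul complex on four elements.

A quasi-isomorphism $K_1\to K_2$ of graded-commutative DG algebras induces quasi-isomorphisms
$$K_1\ltimes\Sigma^5K_1^*\longleftarrow K_1\ltimes\Sigma^5K_2^*\longrightarrow K_2\ltimes\Sigma^5K_2^*.$$
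Apply this to $K\leftarrow K'\to A$ from Step 4. ∎

## 6. Normal and factorial deformations

We use the generic links of Huneke and Ulrich [HU], and prove the statements that we need.

Recall the theorem of Peskine and Szpiro [PS]. Let $\mathfrak a$ be a perfect ideal of height $c$ in a regular local ring $Q$. Let $\alpha\subsetneq\mathfrak a$ be a complete intersection ideal of height $c$. Then $\mathfrak b=\alpha:\mathfrak a$ is perfect of height $c$, we have $\alpha:\mathfrak b=\mathfrak a$, and $\mathfrak a/\alpha$ is a canonical module of $Q/\mathfrak b$.

Call a perfect ideal of height $c$ *good* if it is a complete intersection at every prime of height at most $c+1$ that contains it.

**Lemma 5.** *Let $\mathfrak a=(f_1,\dots,f_r)$ be good of height $c\ge2$ in a regular local ring $Q$. Let $\mathsf X$ be a $c\times r$ matrix of indeterminates. In $Q[\mathsf X]$, put $\alpha=(\mathsf Xf)$ and $\mathfrak b=\alpha:\mathfrak a$.*

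*Then $\alpha$ has height $c$, the ideal $\mathfrak b$ is prime and good, and $(\mathfrak a+\mathfrak b)/\mathfrak b$ is a canonical ideal. If $\mathfrak a$ is prime, then $\mathfrak a+\mathfrak b$ is prime and $Q[\mathsf X]/\mathfrak b$ is normal.*

*Proof.* Over $\operatorname{Spec}Q\setminus V(\mathfrak a)$, the scheme $V(\alpha)$ is a vector bundle of codimension $c$. It is regular and integral, and it agrees there with $V(\mathfrak b)$. In particular, $\alpha$ has height $c$.

A prime of $Q[\mathsf X]$ of height at most $c+1$ that contains $\mathfrak a$ contracts to a prime $\mathfrak p$ with $\mathfrak a_{\mathfrak p}=(y_1,\dots,y_c)$. After a linear change of variables over $Q_{\mathfrak p}$, we have $\alpha=(\mathsf Ny)$ for a generic $c\times c$ matrix $\mathsf N$. The standard formula for linking a complete intersection gives
$$\mathfrak b=(\mathsf Ny,\det\mathsf N),\qquad\mathfrak a+\mathfrak b=(y,\det\mathsf N) \tag{6}$$
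over $Q_{\mathfrak p}$.

Thus $\mathfrak a+\mathfrak b$ has height $c+1$. The unmixed ideal $\mathfrak b$ therefore has no associated prime containing $\mathfrak a$, so it is prime. Also $\mathfrak a\cap\mathfrak b=\alpha$. Hence $(\mathfrak a+\mathfrak b)/\mathfrak b\cong\mathfrak a/\alpha$ is a canonical ideal, and $\mathfrak a+\mathfrak b$ is unmixed of height $c+1$.

At a minimal prime of $\mathfrak a+\mathfrak b$, some minor of $\mathsf N$ of size $c-1$ is a unit. After changing the generators $y$, we get
$$\mathfrak b=(y_1,\dots,y_{c-1},\det\mathsf N) \tag{7}$$
at that prime. So $\mathfrak b$ is good.

Suppose that $\mathfrak a$ is prime. A generic determinant over a domain generates a prime ideal lying over zero. By (6), every associated prime of $\mathfrak a+\mathfrak b$ therefore lies over $\mathfrak a$. Taking $\mathfrak p=\mathfrak a$ in (6) now shows that $\mathfrak a+\mathfrak b$ is prime. By (7), the maximal ideal of $Q[\mathsf X]/\mathfrak b$ at this prime is generated by $y_c$. So this Cohen–Macaulay ring is regular in codimension one, and hence normal. ∎

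**Proposition 6.** *Let $(Q,\mathfrak n)$ be regular local, and let $\mathfrak a\subset\mathfrak n^2$ be good of height $c\ge2$. There is a Cohen–Macaulay normal local domain $\widetilde R$, essentially of finite type over $Q$, such that $\widetilde R/(\mathbf z)\cong Q/\mathfrak a$. Here $\mathbf z$ is a regular sequence that is part of a minimal generating set of the maximal ideal. If $Q/\mathfrak a$ is Gorenstein, then $\widetilde R$ is a Gorenstein unique factorization domain.*

*Proof.* Apply Lemma 5, and localize to
$$(Q_1,\mathfrak n_1)=Q[\mathsf X]_{(\mathfrak n,\mathsf X)}.$$
There $\alpha\subset\mathfrak n_1\mathfrak a$. So $\mathfrak b$ is a proper good prime ideal, and $\alpha:\mathfrak b=\mathfrak aQ_1$. The canonical module $\mathfrak aQ_1/\alpha$ of $Q_1/\mathfrak b$ needs at least $c\ge2$ generators. Hence $\mathfrak b$ is not a complete intersection.

Choose a column $h$ of generators of $\mathfrak b$, and write $\mathsf Xf=\mathsf Y_0h$ for a matrix $\mathsf Y_0$ over $Q_1$. For a generic matrix $\mathsf Y$ of the same size, put
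$$Q_2=Q_1[\mathsf Y]_{(\mathfrak n_1,\mathsf Y-\mathsf Y_0)},\qquad\alpha'=(\mathsf Yh),\qquad\mathfrak a'=\alpha':\mathfrak b,\qquad\widetilde R=Q_2/\mathfrak a'.$$

We have $\mathfrak a'/\alpha'=\operatorname{Hom}(Q_2/\mathfrak bQ_2,\,Q_2/\alpha')$. This is the dual of a maximal Cohen–Macaulay module over a Gorenstein ring. Its formation therefore commutes with reduction modulo the regular sequence $\mathsf Y-\mathsf Y_0$ [BH, 3.3.3]. Thus $\mathfrak a'$ specializes to $\alpha:\mathfrak b=\mathfrak aQ_1$.

By Lemma 5, $\widetilde R$ is a Cohen–Macaulay normal domain. Let $\mathbf z$ consist of the entries of $\mathsf X$ and of $\mathsf Y-\mathsf Y_0$. Then $\widetilde R/(\mathbf z)=Q/\mathfrak a$, and a dimension count shows that $\mathbf z$ is regular.

Since $\mathfrak b$ is not a complete intersection, $\alpha'\neq\mathfrak b$ after localizing at the prime $\mathfrak n_1Q_2$. So $\mathfrak a'\subset\mathfrak n_1Q_2$. It follows that
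$$\mathfrak a'\subset\bigl(\mathfrak aQ_2+(\mathsf Y-\mathsf Y_0)\bigr)\cap\mathfrak n_1Q_2=\mathfrak aQ_2+(\mathsf Y-\mathsf Y_0)\mathfrak n_1 .$$
This ideal lies in the square of the maximal ideal of $Q_2$. Therefore $\mathbf z$ is part of a minimal generating set.

Finally, suppose that $Q/\mathfrak a$ is Gorenstein. Then so is $\widetilde R$. The canonical prime ideal $\mathfrak b\widetilde R$ is then principal, and it is generated by some $h_i$. The ring $\widetilde R[1/h_i]$ is a localization of $Q_1[1/h_i][\mathsf Y]/(\mathsf Yh)$. This last ring is a polynomial ring over the factorial ring $Q_1[1/h_i]$. By Nagata's criterion, $\widetilde R$ is factorial. ∎

The ideals defining $R_{\mathfrak m}$ and $G_{\mathfrak m}$ in $S_{\mathfrak m}$ are good. Combining Propositions 3, 4 and 6 with (F2) gives the following.

**Corollary 7.** *Classes 1 and 2 contain rings whose Koszul complexes are quasi-isomorphic, as DG algebras, to $A$. Classes 3 and 4 contain rings whose Koszul complexes are quasi-isomorphic, as DG algebras, to $\widehat A=A\ltimes\Sigma^5A^*$.*

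**Proof of Theorem C.** In $A$ we have $A_1A_3=0$, since $A_3\subset F$. By (4) and Lemma 1, the product on $A_2$ is $\mu$, composed with the surjection $A_2\to V\to V_0$ and the injection $C=(V\otimes V)/\Theta\subset A_4$.

For $\widehat A$, we have $\widehat A_i=A_i\oplus A_{5-i}^*$. Identify $W^*$ with the space of functionals on $A_1$ that vanish on $F_1$. By (4), no nonzero element of $W$ annihilates $W$. Therefore
$$\widehat A_1\widehat A_3=A_1\cdot A_2^*=W^*.$$
The only additional products in $\widehat A_2\times\widehat A_2$ lie in $A_2\cdot A_3^*\subset W^*$. They vanish modulo $\widehat A_1\widehat A_3$.

The statement about dimensions follows from Proposition 3, since $m=n^2-\dim C$. ∎

## 7. Poincaré series

Let $U$ be the quotient of the tensor algebra $k\langle E^*\rangle$ by the ideal generated by the image of the dual product map $F^*\to E^*\otimes E^*$. We introduce no signs in this definition. By (4), the relations are
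$$uu'-u'u,\qquad u\xi+\xi u,\qquad\mu^*(C^*),$$
for $u,u'\in W^*$ and $\xi\in V^*$.

Put $U_\mu=k\langle V_0^*\rangle/(\mu^*C^*)$. Let $U'$ be the free product of $U_\mu$ with a free algebra on $1+\dim C$ generators. Then $U$ is a skew polynomial ring $U'[u_0,\dots,u_n]$. The $u_j$ commute with each other and anticommute with $V^*$.

Let $h(t)$ be the Hilbert series of $U$ when $W^*$ has degree 2 and $V^*$ has degree 3. Then
$$\frac1{h(t)}=(1-t^2)^{n+1}\left(\frac1{H_{U_\mu}(t^3)}-(1+\dim C)\,t^3\right). \tag{8}$$

Write $E(t)$ and $F(t)$ for the generating polynomials of $E$ and $F$ by homological degree. The first formula below is a graded form of Löfwall's formula [L].

**Lemma 8.** *We have $P_A\ge h$ coefficientwise, and*
$$\frac t{P_A}=\frac{1+t}{h}-1+tE(t)-t^2F(t), \tag{9}$$
$$\frac t{P_{\widehat A}}=\frac t{P_A}-t^7\bigl(F(t^{-1})-tE(t^{-1})+t^2\bigr). \tag{10}$$

*Proof.* Let $\mathcal D_i\subset E^{\otimes i}$ consist of the tensors killed by multiplication in every pair of adjacent positions. Then $\mathcal D=\bigoplus\mathcal D_i$ is the graded dual of $U$. Its series by total degree is $h$.

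Form the complex of free left $A$-modules
$$\mathbb F_i=A\otimes\mathcal D_i,\qquad\partial(a\otimes e_1\otimes\dots\otimes e_i)=ae_1\otimes e_2\otimes\dots\otimes e_i .$$
Give $k$, $E$ and $F$ the additional *weights* 0, 1 and 2. In weight $i\ge1$, the complex is
$$0\to\mathcal D_i\to E\otimes\mathcal D_{i-1}\to F\otimes\mathcal D_{i-2}\to0.$$
By the definition of $\mathcal D_i$, it is exact except at the last term.

Let $\mathcal L\subset F\otimes\mathcal D$ be a homogeneous complement to the boundaries. It is a subcomplex with zero differential, killed by $A_+$, and $\mathbb F/\mathcal L\to k$ is a quasi-isomorphism. Counting by total degree gives
$$\mathcal L(t)=F(t)h-t^{-1}E(t)h+t^{-2}(h-1). \tag{11}$$

For a right $A$-module $M$, there is a long exact sequence
$$\cdots\to(\operatorname{Tor}^A(M,k)\otimes\mathcal L)_i\to H_i(M\otimes_A\mathbb F)\to\operatorname{Tor}_i^A(M,k)\to\cdots,$$
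indexed by resolution degree. Suppose that $M$ has weights at least $w$, and that each $H_i(M\otimes_A\mathbb F)$ is concentrated in weight $w+i$. The left term has weights at least $w+i+2$, so the first arrow is zero. Writing $\eta_M$ for the total-degree series of $H(M\otimes_A\mathbb F)$, we get
$$P^A_M=\frac{\eta_M}{1-t\mathcal L(t)}. \tag{12}$$

For $M=k$, the hypothesis holds with $w=0$ and $\eta_k=h$. This proves $P_A\ge h$, and with (11) it proves (9).

Now take $M=A^*$ and $w=-2$. The graded dual of $A^*\otimes_A\mathbb F$ is a complex
$$0\to U\to E\otimes U\to F\otimes U\to0.$$
Choose a basis $\{\xi\}$ of $E^*$ consisting of $u_0,\dots,u_n$ and a basis of $V^*$. Let $\{e_\xi\}$ be the dual basis. The first map sends $f$ to $\sum e_\xi\otimes\xi f$. It is injective, because $u_0$ is a nonzerodivisor.

An element $\sum e_\xi\otimes f_\xi$ is a cycle exactly when $\sum r_{\xi\zeta}\,\xi f_\zeta=0$ for every defining relation $\sum r_{\xi\zeta}\,\xi\zeta$ of $U$. For a cycle, we thus have $u_0f_{u_1}=u_1f_{u_0}$. Since $u_1$ is a nonzerodivisor modulo $u_0$, we get $f_{u_0}=u_0f$ for some $f$.

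For any other basis element $\xi$, the relation $u_0\xi=\pm\xi u_0$ gives
$$u_0f_\xi=\pm\xi f_{u_0}=u_0\xi f .$$
So $f_\xi=\xi f$, and the cycle is a boundary.

The homology of $A^*\otimes_A\mathbb F$ therefore lies in $F^*\otimes\mathcal D$, and (12) applies. A dimension count gives
$$\eta_{A^*}=h\cdot\bigl(F(t^{-1})-tE(t^{-1})+t^2\bigr).$$
Thus $P^A_{A^*}/P_A=F(t^{-1})-tE(t^{-1})+t^2$. Formula (10) now follows from (F3). ∎

The next lemma is a version of a construction of Löfwall and Roos [LR] and of Jacobsson [J].

**Lemma 9.** *For every quadratic algebra $N$ with $g\ge 1$ generators, there is a map $\mu$ as in Theorem C such that*
$$1/H_{U_\mu}(t)=(1-gt)^2\,(2-H_N(t)).$$

*Proof.* Write $N=k\langle N_1\rangle/(\mathcal R)$ with $\mathcal R\subset N_1\otimes N_1$. Take generators $x_a,y_a,z_a$ of degree one, linear in $a\in N_1$. Brackets denote graded commutators. Let $\mathcal U$ be the algebra with relations
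$$[x_a,y_b]=0,\qquad[x_a,z_b]=[y_b,z_a],\qquad\sum_i[x_{a_i},z_{b_i}]=0\ \text{ for }\sum_ia_i\otimes b_i\in\mathcal R.$$
Each relation is a linear combination of tensors $\xi\otimes\zeta+\zeta\otimes\xi$. So it is a symmetric bilinear form on the dual $V_0$ of the space of generators, and it is alternating in characteristic 2. Taking a finite spanning set of relations as the coordinates of $\mu$, we get $\mathcal U=U_\mu$.

For a word $w=a_1\cdots a_r$, put $z_w=[x_{a_1},[\dots,[x_{a_{r-1}},z_{a_r}]\dots]]$. The first two families of relations give
$$[x_a,z_w]=z_{aw},\qquad[y_b,z_w]=(-1)^{r-1}z_{wb}. \tag{13}$$
By (13) and the third family, $z_w$ depends only on the image of $w$ in $N_+$. By (13) again, multiplication gives a surjection
$$k\langle N_+\rangle\otimes k\langle x\rangle\otimes k\langle y\rangle\to\mathcal U, \tag{14}$$
where $k\langle N_+\rangle$ is the tensor algebra on the graded space $N_+$.

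Conversely, the right sides of (13) define odd derivations $X_a$ and $Y_b$ of $k\langle N_+\rangle$. They satisfy $X_aY_b+Y_bX_a=0$, as one checks on $N_+$. So the graded tensor product $k\langle x\rangle\otimes k\langle y\rangle$, with primitive generators, acts on $k\langle N_+\rangle$.

The resulting smash product has the left side of (14) as its underlying space. It is generated by the $x_a,y_a,z_a$ and satisfies the relations of $\mathcal U$. Hence (14) is bijective. The formula follows, because $k\langle N_+\rangle$ has Hilbert series $1/(2-H_N)$. ∎

**Proof of Theorem B.** Choose $\mu$ by Lemma 9, and take a ring from Corollary 7. By (F1), the left side of (1) is $t/P_A$ or $t/P_{\widehat A}$. By Lemma 8, each of these equals $(1+t)/h$ plus a polynomial with integer coefficients. Now substitute (8) and Lemma 9. ∎

## 8. Proof of Theorem A

We use a quadratic variant of an example of Shearer [S]. Let
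$$N=k\langle a,b,c,z\rangle/(az-za,\ bz-ac,\ cz-ba,\ b^2,\ bc),\qquad\Omega(t)=\prod_{i\ge1}(1+t^i).$$

**Lemma 10.** *Over every field,*
$$\frac1{H_N(t)}=\frac{(1-t)^2}{t(1+t)}\left(\frac{(1+t)^2}{\Omega(t)}-1\right). \tag{15}$$

*Proof.* Order words by length, and then lexicographically from the right with $z$ largest. Use the rewriting rules
$$az\to za,\quad bz\to ac,\quad cz\to ba,\quad bc\to0,\quad ba^iba^i\to0,\quad ba^{i+1}ca^i\to0\qquad(i\ge0).$$
The first three rules give
$$ba^iba^iz\to ba^{i+1}ca^i,\qquad ba^{i+1}ca^iz\to ba^{i+1}ba^{i+1},\qquad bcz\to b^2a.$$
By induction, all the listed rules therefore hold in $N$. These computations also resolve every ambiguity except the overlaps of two monomial rules, which resolve trivially. By the diamond lemma, the irreducible words form a basis of $N$.

An irreducible word is $z^ra^s$ followed by a sequence of syllables $ba^i$ and $ca^i$. Give $ba^i$ size $i+1$, and give $ca^i$ size $i+2$. The only restriction is that a syllable following a $b$-syllable must have strictly smaller size.

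Cut the sequence after each $c$-syllable. A block ending in a $c$-syllable corresponds to a nonempty partition into distinct parts, all at least 2. Its length is one less than the sum of the parts. The remaining tail corresponds to an arbitrary partition into distinct parts. So
$$H_N=\frac1{(1-t)^2}\cdot\frac{\Omega}{1-t^{-1}\bigl(\Omega/(1+t)-1\bigr)},$$
which is equivalent to (15). ∎

Apply Theorem B to this algebra, with $g=4$. Let $P$ be the Poincaré series of any of the four resulting rings.

*The series is transcendental.* For integers $r\ge2$, we have $\Omega(1-1/r)\ge(5/4)^r$. So $\Omega$ grows faster than every power of $(1-t)^{-1}$ as $t\to1^-$. It is therefore transcendental over $\mathbb C(t)$. By (1) and (15), so is $P$.

*The radius is transcendental.* Let $\rho>0$ be the radius of convergence of $P$. By (F1), (F3) and Lemmas 8 and 9, we have the coefficientwise inequalities
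$$P\ge h\ge\frac1{2-H_N(t^3)}\ge\frac1{1-4t^3-11t^6}.$$
Hence $\rho^3<1/4$.

The series $H_N(t^3)$ converges for $|t|^3<1/4$, because $\dim N_i\le4^i$. By Pringsheim's theorem, $\rho$ is a singular point of $P$. So the right side of (1) vanishes at $\rho$. The coefficient of $H_N(t^3)$ in (1) does not vanish there.

Suppose that $\rho$ is algebraic, and put $\tau=\rho^3$. Then $H_N(\tau)$ is algebraic, and by (15) so is $\Omega(\tau)$. Weber's identity expresses the modular invariant $j(\tau)=\tau^{-1}+744+\cdots$, viewed as a function of the nome, as
$$j(\tau)=\frac{(1+256f)^3}{f},\qquad f=\tau\,\Omega(\tau)^{24}.$$
So $j(\tau)$ is algebraic. But the theorem of Barré-Sirieix, Diaz, Gramain and Philibert [BDGP] states that $j(\tau)$ is transcendental for every algebraic $\tau$ with $0<|\tau|<1$. This contradiction shows that $\rho$ is transcendental. ∎

## References

[An] D. Anick, *A counterexample to a conjecture of Serre*, Ann. of Math. 115 (1982).

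[AG] D. Anick, T. Gulliksen, *Rational dependence among Hilbert and Poincaré series*, J. Pure Appl. Algebra 38 (1985).

[Av] L. Avramov, *A cohomological study of local rings of embedding codepth 3*, J. Pure Appl. Algebra 216 (2012); arXiv:1105.3991.

[AKM] L. Avramov, A. Kustin, M. Miller, *Poincaré series of modules over local rings of small embedding codepth or small linking number*, J. Algebra 118 (1988).

[BDGP] K. Barré-Sirieix, G. Diaz, F. Gramain, G. Philibert, *Une preuve de la conjecture de Mahler–Manin*, Invent. Math. 124 (1996).

[B] R. Bøgvad, *Gorenstein rings with transcendental Poincaré-series*, Math. Scand. 53 (1983).

[BH] W. Bruns, J. Herzog, *Cohen–Macaulay Rings*, revised edition, Cambridge University Press, 1998.

[CVW] L. W. Christensen, O. Veliche, J. Weyman, *Trimming a Gorenstein ideal*, J. Commut. Algebra 11 (2019).

[G] T. Gulliksen, *Massey operations and the Poincaré series of certain local rings*, J. Algebra 22 (1972).

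[HU] C. Huneke, B. Ulrich, *Divisor class groups and deformations*, Amer. J. Math. 107 (1985).

[J] C. Jacobsson, *On the double Poincaré series of the enveloping algebras of certain graded Lie algebras*, Math. Scand. 51 (1982).

[JKM] C. Jacobsson, A. Kustin, M. Miller, *The Poincaré series of a codimension four Gorenstein ring is rational*, J. Pure Appl. Algebra 38 (1985).

[K] A. Kustin, *Ideals associated to two sequences and a matrix*, Comm. Algebra 23 (1995).

[KM] A. Kustin, M. Miller, *Classification of the Tor-algebras of codimension four Gorenstein local rings*, Math. Z. 190 (1985).

[LA] G. Levin, L. Avramov, *Factoring out the socle of a Gorenstein ring*, J. Algebra 55 (1978).

[L] C. Löfwall, *On the subalgebra generated by the one-dimensional elements in the Yoneda Ext-algebra*, Lecture Notes in Math. 1183, Springer, 1986.

[LR] C. Löfwall, J.-E. Roos, *Cohomologie des algèbres de Lie graduées et séries de Poincaré–Betti non rationnelles*, C. R. Acad. Sci. Paris 290 (1980).

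[PS] C. Peskine, L. Szpiro, *Liaison des variétés algébriques I*, Invent. Math. 26 (1974).

[R] J.-E. Roos, *A commutative noetherian local ring of embedding dimension 4 having a transcendental series of Betti numbers*, arXiv:1702.04262.

[RS] M. E. Rossi, L. Şega, *Poincaré series of modules over compressed Gorenstein local rings*, Adv. Math. 259 (2014).

[SVW] S. Sam, K. VandeBogert, J. Weyman, *Hook algebras and determinantal varieties*, arXiv:2610.12675.

[S] J. Shearer, *A graded algebra with a non-rational Hilbert series*, J. Algebra 62 (1980).

[W] J. Weyman, *On the structure of free resolutions of length 3*, J. Algebra 126 (1989).
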